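\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{numbered}[lemma]{$\!\!$}
\newenvironment{para}[1]{\begin{numbered}\textbf{#1}\ }{\end{numbered}}
\numberwithin{equation}{section}

\newcommand{\fdb}{Fa\`a di Bruno}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Divergence of Green functions]{\fdb\ formulae and the divergence of
Green functions in Yang--Mills theory and QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the renormalised perturbation series of Yang--Mills theory and of
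massless QCD on $\R^4$ diverge: gauge-invariant two-point functions have radius
of convergence zero at almost every Euclidean time and spatial momentum. The
proof combines the \fdb\ formula for Green functions with an uncertainty
principle for polynomials. For certain correlators of planar Yang--Mills theory
we obtain factorial growth, at least at the rate predicted for the first
renormalon.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The combinatorial theory of renormalisation describes Green functions to all
orders, as formal power series. The purpose of this paper is to show that this
description is strong enough to answer an analytic question: whether the series
converge.

We begin from the \fdb\ formula
$$
\Delta(X)=\sum_{n\ge0} XY^n\otimes X_n ,
$$
in which $X=\sum X_n$ is a combinatorial Green function graded by loop order and
$Y$ is the invariant charge. Van Suijlekom \cite{vS} established formulae of
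this kind in Hopf algebras of Feynman graphs, including those of gauge theories.
G\'alvez-Carrillo, Kock and Tonks \cite{GKT} derived an analogue for $P$-trees
from an equivalence of groupoids, and Kock and Weber \cite{KW} extended it to
operads. The formula says that a change of scale acts on a Green function by
substitution of power series. At each order it determines the highest power of
the logarithm from the lowest orders of the theory. It leaves the constant terms
completely free.

Dyson \cite{Dyson} argued in 1952 that renormalised perturbation series diverge.
This was proved for scalar fields in dimension two by Jaffe \cite{Jaffe}, and in
dimension three by de Calan and Rivasseau \cite{dCR3}. In dimension four one
expects growth like $n!$, caused by instantons \cite{Lipatov} and by renormalons
\cite{tH,Parisi}. The classical rigorous results are upper bounds for the scalar
theory \cite{dCR4,DFR,Kopper}, and the existence of renormalons appears in
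Rivasseau's list of open problems \cite{Riv}. The difficulty is cancellation.
Individual families of graphs do grow factorially, but the constant in front of
the total contribution depends on all orders \cite{Beneke}, and it might vanish
\cite{Suslov}. We know of no published proof of divergence for a gauge-invariant
correlator of a non-abelian gauge theory on $\R^4$.

The closest earlier attempt is that of West \cite{West}, who tried to deduce the
large-order behaviour of the QCD current correlator from the renormalisation
group and analyticity. Brown and Yaffe \cite{BY} showed that these inputs do not
suffice; see also \cite{CFK}. Indeed they are compatible with a series that
converges at every fixed momentum.

We show that the renormalisation group does force divergence when the Green
function is regarded as a function of Euclidean time $t>0$ and spatial momentum
$k>0$. This is the representation
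$\langle O(t,\mathbf k)\,O(0,-\mathbf k)\rangle$ of Hamiltonian and lattice
field theory. It involves no coincident points and no test functions. Our main
theorem (\ref{main}) states that the coefficients $G_n(t,k)$ of a massless
two-point function with running logarithms satisfy
$$
\limsup_{n\to\infty}\frac{|G_n(t,k)|^{1/n}}{\sqrt{\log n}}>0
\qquad\text{for almost all }(t,k).
$$
It applies to Yang--Mills theory with gauge group $SU(N)$ for each $N\ge2$, and
to QCD with each number $N_f\ne 11N/2$ of massless flavours
(Corollary~\ref{gauge}). No formal reparametrisation of the coupling, convergent
or not, restores convergence. Our second theorem (\ref{factorial}) gives
$$
\limsup_{n\to\infty}\bigl(\norm{A_n}/n!\bigr)^{1/n}\ge 11/3
$$
for the momentum-space coefficients $A_n$ of all sufficiently high powers of
$\operatorname{tr}F^2$ in planar Yang--Mills theory (Corollary~\ref{planar}).
The number $11/3$ is the rate predicted for the first ultraviolet renormalon.

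Here is the idea of the proof of the main theorem. The $n$th coefficient is a
polynomial in $\log p^2$ of degree about $n$, and we know only its leading
coefficient. Fourier transformation acts on it by a differential operator built
from Gamma and Bessel functions. On polynomials of degree $n$, the operator
$1/\Gamma(1+\partial)$ behaves like a translation by $\log n$, and
$1/\Gamma(1-\partial)$ like the opposite translation. From two values of $kt$ we
construct a polynomial that can be written in both ways. If the series
converged, this polynomial would be small near both $\log n$ and $-\log n$. Its
leading coefficient forbids this, whatever the other coefficients are.

The results have limits. For a simple gauge group of finite rank we prove
divergence but not factorial growth, and we do not prove that the Adler function
diverges at fixed momentum. Neither follows from our hypotheses
(see~\ref{limits}). Massive theories are not treated. From field theory we use
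only perturbative renormalisability and some low-order coefficients, listed in
Section~\ref{sec:ex}.

\medskip\noindent\textbf{Outline of the paper.}
Section~\ref{sec:fdb} recalls how the \fdb\ formula controls leading logarithms.
In Section~\ref{sec:green} we compute the Fourier transforms and state the main
theorem. Section~\ref{sec:poly} collects estimates for polynomials, and in
Section~\ref{sec:unc} we prove the uncertainty principle and deduce the main
theorem. Section~\ref{sec:fact} treats factorial growth. The applications to
gauge theories are in Section~\ref{sec:ex}.

\section{The \fdb\ formula and leading logarithms}\label{sec:fdb}

\begin{para}{Logarithmic series.}
A \emph{logarithmic series} is an element
$$
\GG(a,\ell)=\sum_{n\ge0}a^nP_n(\ell)\ \in\ \C[\ell][[a]] .
$$
Here $a$ is the coupling and $\ell=\log(p^2/\mu^2)$. We take $\mu=1$ and write
$\partial=d/d\ell$. We say that $\GG$ satisfies a \emph{renormalisation group
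equation} if
\begin{equation}\label{RG}
\partial\GG=(\beta\,\partial_a+\gamma)\,\GG+\eta,\qquad
\beta=ba^2+O(a^3),\quad \gamma=\gamma_1a+O(a^2),
\end{equation}
for some formal series $\beta,\gamma,\eta\in\C[[a]]$. The term $\eta$ allows for
the additive renormalisation of correlators of composite operators. None of
these series is assumed to converge.
\end{para}

\begin{para}{From the \fdb\ formula to the renormalisation group.}
We recall the standard derivation \cite{CK,vS}. Suppose that the completion of a
connected graded commutative bialgebra contains series $X$ and $Y$, with
constant term $1$, such that $\Delta(X)=\sum_n XY^n\otimes X_n$. The
renormalised Feynman rules are characters $\phi_\ell$, polynomial in $\ell$,
which satisfy $\partial\phi_\ell=\sigma*\phi_\ell$ for an infinitesimal
character $\sigma$. Let $\sigma_a$ be $a^n\sigma$ in degree $n$, and put
$\GG=\sum_n a^n\phi_\ell(X_n)$. Since
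$\sigma_a(XY^n)=\sigma_a(X)+n\,\sigma_a(Y)$, the formula gives
$$
\partial\GG=\sum_n\bigl(\sigma_a(X)+n\,\sigma_a(Y)\bigr)a^n\phi_\ell(X_n).
$$
This is \eqref{RG} with $\gamma=\sigma_a(X)$, $\beta=a\,\sigma_a(Y)$ and
$\eta=0$. From now on the \fdb\ formula enters only through \eqref{RG}.
\end{para}

\begin{para}{Landau singularities.}\label{landau}
We say that $\GG$ has a \emph{Landau singularity} if there is an integer $e$
such that $\deg P_n\le n-e$ for all large $n$, and the coefficients $\lambda_n$
of $\ell^{n-e}$ in $P_n$ satisfy $\limsup|\lambda_n|^{1/n}>0$. In other words,
the series of leading logarithms is not entire.
\end{para}

\begin{prop}\label{LL}
Let $\GG$ satisfy \eqref{RG} with $b\ne0$, and put $F_j=\partial^j\GG(a,0)$.
Then either $F_j=0$ for all large $j$, or $\GG$ has a Landau singularity. The
second case holds if some $F_j$ with $j\ge1$ is non-zero, of order $v$ in $a$,
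and $bm+\gamma_1\ne0$ for all integers $m\ge v$.
\end{prop}

\begin{proof}
Put $D=\beta\partial_a+\gamma$. Then $F_{j+1}=DF_j$ for $j\ge1$, and
$$
D(a^m)=(bm+\gamma_1)a^{m+1}+O(a^{m+2}).
$$
Under the last hypothesis, this shows that no later $F_j$ vanishes.

Suppose that no $F_j$ with $j\ge1$ vanishes. Their orders increase strictly.
Since $bm+\gamma_1$ vanishes for at most one $m$, the orders eventually increase
by exactly one at each step. So for large $j$ we have
$F_j=f_ja^{j+e}+\cdots$, with $f_j\neq0$ and $f_{j+1}=(b(j+e)+\gamma_1)f_j$.
Now $\GG=\sum_jF_j\ell^j/j!$. Hence for large $n=j+e$ the polynomial $P_n$ has
degree $j$ and leading coefficient $\lambda_n=f_j/j!$, and
$\lambda_{n+1}/\lambda_n\to b$.
\end{proof}

\begin{para}{Changes of scheme.}\label{scheme}
A change of scheme replaces $\GG$ by $Z(a)\,\GG(\psi(a),\ell)+\zeta(a)$, for
formal series $Z=1+O(a)$, $\psi=a+O(a^2)$ and $\zeta$. This preserves the form
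of \eqref{RG}, the number $b$, and the property that no $F_j$ with $j\geq1$
vanishes. So the alternative in Proposition~\ref{LL} is the same in every
scheme.
\end{para}

\section{Two-point functions, and the Main Theorem}\label{sec:green}

\begin{para}{Symbols.}
A power series $A(u)$ defines an operator $A(\partial)$ on $\C[\ell]$, which
does not raise degrees. We call $A$ its \emph{symbol}. For $A$ holomorphic near
$0$, the Leibniz rule gives
\begin{equation}\label{symbol}
P(\partial_u)\bigl(A(u)e^{u\ell}\bigr)\big|_{u=0}=\bigl(A(\partial)P\bigr)(\ell).
\end{equation}
\end{para}

\begin{para}{Time and momentum.}
Fix a real number $\alpha$. The \emph{two-point function} associated with $\GG$
is the formal series
$$
\widehat G(p)=(p^2)^{-\alpha}\,\GG(a,\log p^2),\qquad p\in\R^d\setminus\{0\}.
$$
Write $p=(\omega,\mathbf k)$ and $k=|\mathbf k|>0$. For $t>0$ the coefficients
of the Green function in the time--momentum representation are
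$$
G_n(t,k)=\frac1{2\pi}\int_{\R}e^{i\omega t}\,
\frac{P_n(\log(\omega^2+k^2))}{(\omega^2+k^2)^{\alpha}}\,d\omega .
$$
The integral is a Fourier transform of tempered distributions. Contact terms,
that is, polynomials in $p$, do not contribute to it.

Basset's formula \cite[10.32.11]{DLMF} says that
$$
\frac1{2\pi}\int_\R\frac{e^{i\omega t}\,d\omega}{(\omega^2+k^2)^{\sigma}}
=\frac{1}{\sqrt\pi\,\Gamma(\sigma)}\Bigl(\frac t{2k}\Bigr)^{\sigma-1/2}
K_{\sigma-1/2}(kt).
$$
As distributions on $t>0$ both sides are entire in $\sigma$, so the formula
holds for all $\sigma$. Introduce the coordinates $z=kt$ and $s=\log(2k/t)$, and
put
$$
\nu_0=\alpha-\tfrac12,\qquad
M_z(u)=\frac{K_{\nu_0-u}(z)}{\Gamma(\alpha-u)},\qquad P^z=M_z(\partial)P .
$$
Taking $\sigma=\alpha-u$ and applying \eqref{symbol}, we find
\begin{equation}\label{TMR}
G_n(t,k)=\pi^{-1/2}e^{-\nu_0s}\,P_n^z(s).
\end{equation}
\end{para}

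\begin{para}{Position space.}
Suppose $\alpha<d/2$. For $\operatorname{Re}\sigma<d/2$, the inverse Fourier
transform of $(p^2)^{-\sigma}$ at $x\ne0$ is
$(4\pi)^{-d/2}(4/x^2)^{d/2-\sigma}\,\Gamma(d/2-\sigma)/\Gamma(\sigma)$.
So the $n$th coefficient in position space is
$(4\pi)^{-d/2}(4/x^2)^{d/2-\alpha}\widetilde P_n(\log(4/x^2))$, where
\begin{equation}\label{pos}
\widetilde P=\frac{\Gamma(d/2-\alpha+\partial)}{\Gamma(\alpha-\partial)}\,P .
\end{equation}
This multiplier is well known, and its zeros have been used to subtract
renormalons \cite{HST}.
\end{para}

\begin{thm}\label{main}
Let $\GG$ have a Landau singularity. For every $z>0$, with at most one
exception, the inequality
$$
\limsup_{n\to\infty}\frac{|G_n(t,k)|^{1/n}}{\sqrt{\log n}}>0
$$
holds at all points of the hyperbola $kt=z$ outside a set of Hausdorff dimension
zero. In particular, $\sum_n a^nG_n(t,k)$ has radius of convergence zero for
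almost all $(t,k)$.
\end{thm}

The same method compares momentum space with position space.

\begin{thm}\label{either}
Let $\GG$ have a Landau singularity, and let $\alpha<d/2$. At least one of the
series $\sum a^nP_n(\ell)$ and $\sum a^n\widetilde P_n(\ell)$ has radius of
convergence zero for all real $\ell$ outside a set of Hausdorff dimension zero.
\end{thm}

\section{Estimates for polynomials}\label{sec:poly}

For $c\in\C$ put $\norm P_c=\max_{|\ell-c|\le1}|P(\ell)|$, and write
$\norm P=\norm P_0$. The letters $C$ and $c$ also denote positive constants,
which may change from line to line. They never depend on $n$ or on the
polynomial.

\begin{para}{Forward and backward symbols.}
We call an entire function $A$ \emph{forward} if
$$
|n^uA(u)|\le C^n\qquad\text{for all integers }n\ge1\text{ and all }|u|\le n .
$$
We call it \emph{backward} if $A(-u)$ is forward.
\end{para}

\begin{lemma}\label{hankel}
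Let $w_0\in\C$ and $z>0$. The functions $1/\Gamma(w_0+u)$ and $I_{w_0+u}(z)$
of $u$ are forward.
\end{lemma}

\begin{proof}
For $y\ge0$ put $E_y(w)=\sum_{m\ge0}y^m/(m!\,\Gamma(w+m))$. Then
$E_0=1/\Gamma$ and $I_\nu(z)=(z/2)^\nu E_{z^2/4}(\nu+1)$. Multiplication by
$(z/2)^u$ preserves forward functions, so it suffices to treat $E_y(w_0+u)$.

Apply Hankel's formula $1/\Gamma(w)=\frac1{2\pi i}\int e^\tau\tau^{-w}d\tau$ to
each term, and replace $\tau$ by $n\tau$. This gives
$$
n^{w-1}E_y(w)=\frac1{2\pi i}\int_H e^{n\tau+y/(n\tau)}\,\tau^{-w}\,d\tau ,
$$
where $H$ runs from $-\infty$ to $-1$, around the unit circle, and back. Let
$w=w_0+u$ with $|u|\le n$. On $H$ we have $|e^{y/(n\tau)}|\le e^y$ and
$|\tau^{-w}|\le(e^\pi|\tau|)^{n+|w_0|}$. On the circle $|e^{n\tau}|\le e^n$. On
the rays $\tau=-x$, $x\ge1$, we have $e^{-nx}x^n\le e^{-x/2}$. So the integral
is at most $C^n$. Finally $n^u=n^{w-1}n^{1-w_0}$ and $|n^{1-w_0}|\le C^n$.
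\end{proof}

The next lemma says that forward and backward symbols act as opposite
translations, up to an exponential factor.

\begin{lemma}\label{shift}
Let $\deg P\le n$, with $n\ge1$. If $A$ is forward, then
$\norm{A(\partial)P}_{\log n}\le C^n\norm P$. If $A$ is backward, then
$\norm{A(\partial)P}_{-\log n}\le C^n\norm P$.
\end{lemma}

\begin{proof}
Let $A$ be forward, and write $n^uA(u)=\sum_jc_ju^j$. Cauchy's estimate on
$|u|=n$ gives $|c_j|\le C^nn^{-j}$. Bernstein's inequality on the unit disc
gives $\norm{P^{(j)}}\le n^j\norm P$. Since $n^\partial$ is translation by
$\log n$,
$$
\bigl(A(\partial)P\bigr)(\ell+\log n)=\sum_{j=0}^nc_jP^{(j)}(\ell).
$$
For $|\ell|\le1$ this is at most $(n+1)C^n\norm P$. For the backward case,
replace $\ell$ by $-\ell$.
\end{proof}

\begin{lemma}\label{twodiscs}
Let $P$ have degree $n\ge3$ and leading coefficient $\lambda$. Let the symbol
$B$ vanish to order at most one at $0$, and put $Q=B(\partial)P$. Then
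$$
\norm Q_{\log n}\,\norm Q_{-\log n}\ \ge\ |\lambda|^2(c\log n)^n ,
$$
where $c>0$ depends only on $B$.
\end{lemma}

\begin{proof}
The polynomial $Q$ has degree $n$ or $n-1$. Its leading coefficient $\lambda'$
is $B(0)\lambda$ or $nB'(0)\lambda$ respectively, so $|\lambda'|\ge c|\lambda|$.
Put $L=\log n$. Jensen's formula gives
$$
\norm Q_{\pm L}\ge|\lambda'|\prod_r\max(1,|r\mp L|),
$$
where $r$ runs over the roots of $Q$. Every root is at distance at least $L$
from $L$ or from $-L$. So the product of the two norms is at least
$|\lambda'|^2L^{n-1}$, and $L\le2^n$.
\end{proof}

To pass from norms to values we use a form of the Bernstein--Walsh principle.
P\'erez-Marco \cite{PM} has applied this principle to divergent series in
dynamics.

\begin{lemma}\label{BW}
Let $R_n$ be non-zero polynomials of degree $O(n)$, indexed by an infinite set
of integers. The set $E$ of real $s$ for which
$(|R_n(s)|/\norm{R_n})^{1/n}\to0$ has Hausdorff dimension zero.
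\end{lemma}

\begin{proof}
The set $E$ is Borel. If its dimension is positive, Frostman's lemma provides a
probability measure $m$ on a compact subset of $E$, such that discs of radius
$\delta$ have measure at most $C\delta^\varepsilon$ for some $\varepsilon>0$.
Then
$$
\int\log|s-r|\,dm(s)\ge\log(1+|r|)-C\qquad\text{for all }r\in\C .
$$
Write $R_n=\lambda\prod(s-r_i)$. Since $\norm{R_n}\le|\lambda|\prod(1+|r_i|)$,
the functions $f_n=\frac1n\log(\norm{R_n}/|R_n|)$ satisfy $\int f_n\,dm\le C$.
They are uniformly bounded below on the support of $m$, because
$|R_n(s)|\le\max(1,|s|)^{\deg R_n}\norm{R_n}$. But $f_n\to+\infty$ on $E$,
contradicting Fatou's lemma.
\end{proof}

\section{The uncertainty principle}\label{sec:unc}

\begin{thm}\label{unc}
Fix $\alpha\in\R$, and let $P$ be a polynomial of degree $n\ge3$ with leading
coefficient $\lambda$.
\begin{enumerate}
\item For $0<z_1<z_2$ there is $c>0$, independent of $P$ and $n$, such that
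$$
\norm{P^{z_1}}+\norm{P^{z_2}}\ \ge\ |\lambda|\,(c\log n)^{n/2}.
$$
\item For $\alpha<d/2$ there is $c>0$, independent of $P$ and $n$, such that
$$
\norm P\,\norm{\widetilde P}\ \ge\ |\lambda|^2(c\log n)^n .
$$
\end{enumerate}
\end{thm}

\begin{proof}
We begin with (2). By \eqref{pos},
$$
Q:=\frac1{\Gamma(\alpha-\partial)}\,P
=\frac1{\Gamma(d/2-\alpha+\partial)}\,\widetilde P .
$$
By Lemma~\ref{hankel} the first symbol is backward and the second is forward.
Lemma~\ref{shift} gives $\norm Q_{-\log n}\le C^n\norm P$ and
$\norm Q_{\log n}\le C^n\norm{\widetilde P}$. The zeros of $1/\Gamma$ are
simple, so Lemma~\ref{twodiscs} applies and proves (2).

For (1), consider the cross product
$$
W(\nu)=I_\nu(z_2)K_\nu(z_1)-I_\nu(z_1)K_\nu(z_2).
$$
We have $K_{-\nu}=K_\nu$ and $I_{-\nu}=I_\nu+\frac2\pi\sin(\pi\nu)K_\nu$
\cite[\S10.27]{DLMF}. So $W$ does not change when $I_\nu$ is replaced by
$I_{-\nu}$, and $W$ is even. For $\nu\ge0$, the functions $I_\nu$ and $K_\nu$
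are positive on $(0,\infty)$, the first increasing and the second decreasing.
Hence $W(\nu)>0$ for all real $\nu$. It follows that
$$
B(u)=\frac{W(\nu_0-u)}{\Gamma(\alpha-u)}
$$
vanishes to order at most one at $0$.

The two expressions for $W$ give two expressions for $Q=B(\partial)P$:
\begin{align*}
Q&=I_{\nu_0-\partial}(z_2)\,P^{z_1}-I_{\nu_0-\partial}(z_1)\,P^{z_2}\\
 &=I_{\partial-\nu_0}(z_2)\,P^{z_1}-I_{\partial-\nu_0}(z_1)\,P^{z_2}.
\end{align*}
The symbols in the first line are backward, and those in the second are forward.
By Lemma~\ref{shift}, both $\norm Q_{-\log n}$ and $\norm Q_{\log n}$ are at
most $C^n(\norm{P^{z_1}}+\norm{P^{z_2}})$. Now apply Lemma~\ref{twodiscs}.
\end{proof}

\begin{para}{Proof of Theorem~\ref{main}.}
By \ref{landau} there are $\delta>0$ and infinitely many $n$ for which $P_n$ has
degree $n-e$ and leading coefficient of modulus at least $\delta^n$. For
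$z_1\ne z_2$ and all large such $n$, Theorem~\ref{unc}(1) gives
$$
\norm{P_n^{z_1}}+\norm{P_n^{z_2}}\ge(c\log n)^{n/2}.
$$
So there is at most one $z$ for which
$\norm{P_n^z}^{1/n}/\sqrt{\log n}\to0$.

For any other $z$, there are $c>0$ and infinitely many $n$ with
$\norm{P_n^z}\ge(c\log n)^{n/2}$. Apply Lemma~\ref{BW} to these polynomials. It
shows that
$$
\limsup|P_n^z(s)|^{1/n}/\sqrt{\log n}>0
$$
for all real $s$ outside a set of dimension zero. By \eqref{TMR} this is the
first assertion. The second follows from Fubini's theorem, since $(z,s)$ are
smooth coordinates on the quadrant $t,k>0$.\qed
\end{para}

\begin{para}{Proof of Theorem~\ref{either}.}
By Theorem~\ref{unc}(2), one of the sequences $\norm{P_n}$ and
$\norm{\widetilde P_n}$ exceeds $(c\log n)^{n/2}$ infinitely often. Apply
Lemma~\ref{BW} to that subsequence.\qed
\end{para}

\section{Factorial growth for powers of a Green function}\label{sec:fact}

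Products of Green functions in position space give more information. In this
section $d=4$.

\begin{para}{Setting.}\label{setting}
Let $\Delta\ge2$ be an integer, and consider a position-space two-point function
$G(x)=(4/x^2)^\Delta\,\widetilde\GG(a,\log(4/x^2))$. We assume that
\begin{equation}\label{inv}
\partial\widetilde\GG=\beta\,\partial_a\widetilde\GG,\qquad
\beta=ba^2+O(a^3),\quad b\ne0,
\end{equation}
and that $\widetilde\GG(a,0)$ is non-zero, of order $m\ge1$ in $a$.

For an integer $q\ge2$, the Fourier transform of $G(x)^q$ has the form
$(p^2)^{q\Delta-2}\,\Pi_q(a,\ell)$, up to contact terms. The \emph{Adler
function} $\partial\Pi_q$ does not depend on the contact terms. By \eqref{pos}
with $\alpha=2-q\Delta$, it is a constant multiple of
$$
A_q=\sum_na^nA_{q,n}(\ell):=N_q(\partial)\,\widetilde\GG^{\,q},\qquad
N_q(u)=\frac{u\,\Gamma(2-q\Delta-u)}{\Gamma(q\Delta+u)} .
$$
In the disc $|u|<2$ the function $N_q$ has no zeros, and its only poles are
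simple poles at $\pm1$.
\end{para}

\begin{thm}\label{factorial}
For all sufficiently large $q$,
$$
\limsup_{n\to\infty}\bigl(\norm{A_{q,n}}/n!\bigr)^{1/n}\ge|b| .
$$
For these $q$, the Borel transform $\sum_nA_{q,n}(\ell)\,\tau^n/n!$ has a finite
radius of convergence for all real $\ell$ outside a set of Hausdorff dimension
zero.
\end{thm}

For the proof we rescale $a$ and $\widetilde\GG$ so that
$$
\beta=a^2+\rho a^3+\cdots=\sum_i\beta_ia^i,\qquad
\widetilde\GG(a,0)=a^m\Phi(a),\quad \Phi=1+\Phi_1a+\cdots .
$$
Let $\AAA$ be the set of series $\sum c_na^n$ with $|c_n|\le C\theta^nn!$ for
some $C$ and some $\theta<1$. It is closed under differentiation, multiplication
by $a$, and division by $a$ when the constant term vanishes. The following
estimate is of a familiar kind; compare \cite{Bor}.

\begin{lemma}\label{powers}
The set $\AAA$ is an algebra. Let $\Psi=1+\sum_{r\ge1}\Psi_ra^r$ satisfy
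$|\Psi_r|\le C_0\theta^rr!$ with $\theta<1$. Then, for $\sigma\in\C$ and
$r\ge1$,
\begin{equation}\label{powerbound}
\bigl|[a^r]\Psi^\sigma\bigr|\le\theta^r\sum_{j=1}^r
\Bigl|\binom\sigma j\Bigr|(4C_0)^j\,(r-j+1)! ,
\end{equation}
and $\Psi^\sigma\in\AAA$.
\end{lemma}

\begin{proof}
We have $\sum_{i=1}^{n-1}\binom ni^{-1}\le4/n$, that is,
$\sum_{i=1}^{n-1}i!\,(n-i)!\le4(n-1)!$. This gives closure under products. By
induction on $j$ it also gives
$$
\sum_{r_1+\dots+r_j=r,\ r_i\ge1}r_1!\cdots r_j!\ \le\ 4^{j-1}(r-j+1)! .
$$
Inserting this in the binomial series proves \eqref{powerbound}. The last
assertion follows because $(r-j+1)!\le r!/j!$ and $\binom\sigma j$ grows at most
exponentially in $j$.
\end{proof}

\begin{para}{Reversed polynomials.}\label{reversed}
Let $\sum a^nP_n(\ell)$ be a solution of \eqref{inv} whose value at $\ell=0$ is
$H=\sum H_na^n=a^\kappa+\cdots$, with $\kappa\ge2$. Then
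$P_n'=\sum_{j<n}j\beta_{n+1-j}P_j$, and so $\deg P_n\le n-\kappa$. For
$n\ge\kappa$ put
$$
y_n(u)=\frac{(\kappa-1)!}{(n-1)!}\sum_{j}P_n^{(j)}(0)\,u^{n-\kappa-j},\qquad
f_n(u)=\frac{(\kappa-1)!}{(n-1)!}\,H_n\,u^{n-\kappa},
$$
and put $y_n=f_n=0$ for $n<\kappa$. These polynomials play the role of the
modified Borel transform of \cite{BYZ}. For any symbol $N$,
\begin{equation}\label{extract}
\bigl(N(\partial)P_n\bigr)(\ell)
=\frac{(n-1)!}{(\kappa-1)!}\,[u^{n-\kappa}]\bigl(N(u)\,e^{u\ell}\,y_n(u)\bigr).
\end{equation}
The formula for $P_n'$ becomes
\begin{equation}\label{rec}
y_n-y_{n-1}=f_n+\sum_{i=1}^{n-1-\kappa}c_{n,i}\,u^i\,y_{n-1-i},\qquad
c_{n,i}=\frac{\beta_{i+2}}{i!\binom{n-1}i}.
\end{equation}
Note that $c_{n,1}=\rho/(n-1)$, and that $i\le n-3$ in the sum. So if
$\beta\in\AAA$, there are $C$ and $\theta<1$, depending only on $\beta$, such
that in this range
\begin{equation}\label{cbound}
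|c_{n,i}|\le C\theta^i/n\quad(i\ge1),\qquad
|c_{n,i}|\le C\theta^i/n^2\quad(i\ge2).
\end{equation}
\end{para}

\begin{lemma}\label{upper}
If $\beta,H\in\AAA$, there is $R\in(1,2)$ such that $\max_{|u|\le R}|y_n(u)|$
grows at most polynomially in $n$.
\end{lemma}

\begin{proof}
Choose $R>1$ so close to $1$ that $\theta R<1$ and the numbers
$\varepsilon_n=\max_{|u|\le R}|f_n|$ are summable. Let
$Y_n=\max_{j\le n}\max_{|u|\le R}|y_j|$. By \eqref{rec} and \eqref{cbound},
$Y_n\le(1+C/n)Y_{n-1}+\varepsilon_n$.
\end{proof}

The number $y_n(1)$ will be the coefficient of the renormalon. The following
Main Lemma shows that it does not cancel when $q$ is large, because then only
the first correction $\Phi_1$ matters, and this exponentiates.

\begin{lemma}\label{lower}
Suppose $\beta,\Phi\in\AAA$. Take $\kappa=mq$ and $H=a^\kappa\Phi^q$. For each
sufficiently large $q$ there is $c>0$ such that $|y_n(1)|\ge c\,n^{-|\rho|}$ for
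all large $n$.
\end{lemma}

\begin{proof}
Throughout, $u=1$, and the implied constants are independent of $q$. Enlarge
$\theta<1$ so that also $|\Phi_r|\le C_0\theta^rr!$. We have
$$
f_{\kappa+r}=\frac{[a^r]\Phi^q}{\kappa(\kappa+1)\cdots(\kappa+r-1)} .
$$
For $1\le j\le r$ the denominator is at least $\kappa^j(r-j+1)!$, and
$\binom qj\le\kappa^j/j!$. So \eqref{powerbound} gives
$|f_{\kappa+r}|\le e^{4C_0}\theta^r$. For fixed $r$, the numerator is a
polynomial in $q$ of the form $(\Phi_1q)^r/r!+O_r(q^{r-1})$. Hence
\begin{equation}\label{flimit}
f_{\kappa+r}\longrightarrow(\Phi_1/m)^r/r!\qquad(q\to\infty).
\end{equation}

Let $n>\kappa$. In \eqref{rec}, write the term with $i=1$ as
$$
\frac\rho{n-1}\,y_{n-1}-\frac\rho{n-1}\,(y_{n-1}-y_{n-2}),
$$
and use \eqref{rec} again on the last bracket. By \eqref{cbound} we obtain
$$
y_n-\Bigl(1+\frac\rho{n-1}\Bigr)y_{n-1}
=f_n-\frac{\rho f_{n-1}}{n-1}
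+O\Bigl(\frac1{n^2}\sum_{i\ge1}\theta^i|y_{n-i}|\Bigr).
$$
Fix $\theta'\in(\theta,1)$, and take $q$ so large that
$|1+\rho/j|\ge\theta/\theta'$ for all $j\ge\kappa$. Put
$$
w_n=\prod_{j=\kappa}^{n-1}(1+\rho/j),\qquad x_n=y_n/w_n .
$$
Then $x_\kappa=f_\kappa=1$, and $|w_{n-i}/w_n|\le(\theta'/\theta)^i$. Dividing
by $w_n$ gives
$$
x_n-x_{n-1}=\frac{f_n}{w_n}+O\Bigl(\frac{\theta'^{\,n-\kappa}}\kappa\Bigr)
+O\Bigl(\frac1{n^2}\max_{j<n}|x_j|\Bigr),
$$
where $f_n/w_n=O(\theta'^{\,n-\kappa})$. Sum over $n$, using
$\sum_{n>\kappa}n^{-2}\le1/\kappa$. We find
$\max_{j\le n}|x_j|\le C+(C/\kappa)\max_{j\le n}|x_j|$. For large $q$ the $x_n$
are therefore bounded uniformly in $n$ and $q$, and then
$$
x_n=\sum_{r=0}^{n-\kappa}\frac{f_{\kappa+r}}{w_{\kappa+r}}+O(1/\kappa).
$$
For fixed $r$ we have $w_{\kappa+r}\to1$ as $q\to\infty$. By \eqref{flimit} and
dominated convergence, the infinite series
$\sum_rf_{\kappa+r}/w_{\kappa+r}$ tends to $e^{\Phi_1/m}\ne0$. So for each large
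$q$ we have $\liminf_n|x_n|>0$. Finally, for fixed $q$, the product $w_n$ is
asymptotic to a non-zero multiple of $n^\rho$.
\end{proof}

\begin{para}{Proof of Theorem~\ref{factorial}.}
With our normalisation $b=1$. Call $q\ge2$ \emph{bad} if
$\limsup(\norm{A_{q,n}}/n!)^{1/n}<1$. We must show that only finitely many $q$
are bad, so we may assume that one is.

We first show that then $\beta,\Phi\in\AAA$. Let $q$ be bad and $\kappa=mq$. By
Cauchy's estimate, $A_q(a,0)$ and $\partial A_q(a,0)$ belong to $\AAA$. The
series $A_q$ satisfies \eqref{inv}, because $\widetilde\GG^{\,q}$ does. Also
$A_q(a,0)=N_q(0)a^\kappa+\cdots$. By Lemma~\ref{powers},
$$
\beta=\frac{\partial A_q(a,0)}{\partial_aA_q(a,0)}\ \in\ \AAA .
$$
Apply \ref{reversed} and Lemma~\ref{upper} to $A_q/N_q(0)$. The symbol $1/N_q$
is holomorphic for $|u|<2$. So \eqref{extract} and Cauchy's estimate on $|u|=R$
show that the $n$th coefficient of
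$$
a^\kappa\Phi^q=\bigl(N_q(\partial)^{-1}A_q\bigr)(a,0)
$$
is $O(n!\,n^CR^{-n})$. Thus $\Phi^q\in\AAA$, and $\Phi\in\AAA$ by
Lemma~\ref{powers}.

Now let $q$ be any integer large enough for Lemma~\ref{lower}, and apply
\ref{reversed} to $\widetilde\GG^{\,q}$. Write the coefficient in
\eqref{extract} as a contour integral, and move the contour to $|u|=R$. Let
$r_\pm\ne0$ be the residues of $N_q$ at $\pm1$. By Lemma~\ref{upper}, for
$|\ell|\le1$,
$$
\frac{(\kappa-1)!}{(n-1)!}\,A_{q,n}(\ell)
=-r_+e^{\ell}\,y_n(1)+(-1)^{n-\kappa}r_-e^{-\ell}\,y_n(-1)+O(n^CR^{-n}).
$$
The second term cancels in the combination $\exp(1)A_{q,n}(1)-A_{q,n}(0)$. By
Lemma~\ref{lower}, this combination has modulus at least
$c\,(n-1)!\,n^{-|\rho|}$ for large $n$. So $q$ is not bad.

The assertion about the Borel transform follows from Lemma~\ref{BW}.\qed
\end{para}

\section{Examples}\label{sec:ex}

\begin{para}{Input from field theory.}\label{input}
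We use the following standard results on massless renormalisable theories in
dimensional renormalisation \cite{BM,Collins}. At non-zero Euclidean momentum,
each order of a renormalised two-point function is finite. Its scalar form
factors are powers of $p^2$ times polynomials in $\ell$. For a field or operator
that renormalises multiplicatively, they satisfy \eqref{RG}.

Consider gauge group $SU(N)$ with $N_f$ massless quark flavours, and put
$a=g^2/(4\pi)^2$. Then $b=-(11N-2N_f)/3$ \cite{GW,Pol}. Conserved vector
currents have $\gamma=0$ \cite{Collins}. In the pure gauge theory so does the
trace anomaly $\Theta=(\beta/a)\operatorname{tr}F_{\mu\nu}F_{\mu\nu}$
\cite{CDJ}.
\end{para}

\begin{para}{Yang--Mills theory.}\label{YM}
Take $N_f=0$. The two-point function of $\Theta$ is $(p^2)^2\GG$, so
$\alpha=-2$. Its lowest order is the one-loop graph with two gluon lines, which
gives $\partial\GG=c\,a^2+O(a^3)$ with $c\ne0$. Proposition~\ref{LL} applies
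with $j=1$, $v=2$ and $\gamma_1=0$.
\end{para}

\begin{para}{QCD.}\label{QCD}
Let $N_f\ge1$. The correlator of a vector current is
$(p^2\delta_{\mu\nu}-p_\mu p_\nu)\,\GG$. For a spatial component orthogonal to
$\mathbf k$ it equals $p^2\GG$, so $\alpha=-1$. The Adler function is
$$
\partial\GG=c\,\bigl(1+3C_Fa+O(a^2)\bigr),\qquad c\ne0,\quad
C_F=\frac{N^2-1}{2N},
$$
by \cite{AG}. Hence $\partial^2\GG=3cC_Fb\,a^2+O(a^3)$. If $b\ne0$,
Proposition~\ref{LL} applies with $j=2$, $v=2$ and $\gamma_1=0$.
\end{para}

Together with Theorem~\ref{main} and \ref{scheme}, these computations give:

\begin{cor}\label{gauge}
Let $N\ge2$. Consider the trace-anomaly correlator of $SU(N)$ Yang--Mills theory
on $\R^4$, or the transverse vector-current correlator of massless QCD with
$1\le N_f\ne11N/2$. In every renormalisation scheme, its perturbation series has
radius of convergence zero at almost every Euclidean time and spatial momentum.
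\end{cor}

By Theorem~\ref{either}, moreover, these correlators cannot converge both in
momentum space and in position space.

\begin{para}{The planar limit.}
Now let $a=g^2N/(4\pi)^2$ and $N\to\infty$, so that $b=-11/3$. The limit $G(x)$
of the two-point function of $O=\Theta/N$ satisfies the hypotheses of
\ref{setting}, with $\Delta=4$ and $m=2$, by \ref{YM} and \eqref{pos}. Order by
order, the connected $j$-point functions of $O$ are of size $N^{2-j}$
\cite{tHplanar}. So for $x\ne0$ the two-point function of the multi-trace
operator $O^q$ tends to $q!\,G(x)^q$. Theorem~\ref{factorial} gives the
following.
\end{para}

\begin{cor}\label{planar}
In planar Yang--Mills theory, for all sufficiently large $q$, the coefficients
of the Adler function of $O^q$ satisfy
$\limsup(\norm{A_{q,n}}/n!)^{1/n}\ge11/3$. Its Borel transform has a finite
radius of convergence at almost every Euclidean momentum.
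\end{cor}

The number of planar graphs grows only exponentially with the order \cite{KNN},
so this factorial growth comes from the amplitudes themselves. At finite $N$ the
same argument applies to the gauge group $SU(N)^q$, with equal couplings, and
the operator $\Theta_1\cdots\Theta_q$.

\begin{para}{Other theories.}
Theorem~\ref{main} is not special to non-abelian fields. For the propagator of
massless $\phi^4$ theory we have $b\neq 0$ and $\gamma_1=0$, and $F_1$ has order
$2$. For the transverse photon propagator of massless QED we have
$\gamma=\beta/a$ and $F_1=ba+\cdots$ with $b\ne0$. Proposition~\ref{LL} applies
in both cases. The theorem also allows several couplings: fix their values and
let $a$ count loops. The hypothesis~\ref{landau} is then a condition on the
leading logarithms alone.
\end{para}

\begin{para}{The role of the hypotheses.}\label{limits}
Some running is necessary. If $\beta=\eta=0$ then $\GG=F(a)e^{\gamma(a)\ell}$.
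By \eqref{TMR}, the time--momentum series is
$\pi^{-1/2}e^{(\gamma-\nu_0)s}F\,M_z(\gamma)$, which converges whenever $F$ and
$\gamma$ do.

Next take $\alpha=1$ and $\GG=a/(1-a\ell)$. This satisfies \eqref{RG} and has a
Landau singularity, yet it converges at every fixed momentum, in agreement with
\cite{BY}. The function $M_z$ is entire and bounded by $e^{Cr\log r}$ on
$|u|=r\ge2$. Cauchy's estimate with $r=n/\log n$ therefore gives
$|G_n(t,k)|\le(C\log n)^n$. So the hypothesis of Theorem~\ref{main} does not
imply factorial growth.

Finally, $M_{z_0}(\partial)^{-1}\GG$ satisfies the same equation, and its
time--momentum series converges on the whole hyperbola $kt=z_0$. So the one
exceptional value in Theorem~\ref{main} can occur.
\end{para}

\end{document}
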